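\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\def\kt{\K_\gamma[t^{\pm1}]}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{null}

\begin{document}

\title[Monotonicity of Reidemeister torsion]{Monotonicity of Reidemeister torsion beyond amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Degrees of Reidemeister torsions over skew fields bound the Thurston norm from below. Cochran, Harvey and Friedl showed that enlarging the coefficient group cannot weaken these bounds, provided that the groups are locally indicable and amenable. We extend this theorem to a large class of non--amenable groups and to arbitrary compatible representations. On the way we prove that poly--free groups are Lewin groups. We then show that monotonicity is false for general locally indicable groups, already for knots. The example disproves Jaikin-Zapirain's conjecture that the Hughes--free skew field of a locally indicable group is universal.
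\end{abstract}
\maketitle

\section{Introduction}

We begin with the coefficients. Let $\K$ be a skew field with an automorphism $\gamma$. We write $\kt$ for the Laurent polynomial ring in which $ta=\gamma(a)t$, and $\K_\gamma(t)$ for its quotient field. The degree of a non--zero Laurent polynomial is its highest exponent minus its lowest exponent. It extends to a homomorphism $\K_\gamma(t)^\times\to\Z$, so it can be evaluated on Dieudonn\'e determinants. We put $\deg 0=-\infty$.

Throughout, $M$ is either a compact connected orientable 3--manifold with empty or toroidal boundary, or a finite connected 2--complex with $\chi(M)=0$, and $\phi:\pi_1(M)\to\Z$ is an epimorphism. A representation $\beta:\pi_1(M)\to\GL(\kt,e)$ is \emph{$\phi$--compatible} if $\beta(g)\in\GL(\K,e)t^{\phi(g)}$ for all $g$. Its Reidemeister torsion $\tau(M,\beta)$ is defined when $H_*(M;\K_\gamma(t)^e)=0$. Otherwise we put $\deg\tau(M,\beta)=-\infty$, so that an inequality between degrees also says that the larger side is defined whenever the smaller one is. For 3--manifolds, Friedl \cite[Theorem~1.2]{Fr07} proved that $\frac1e\deg\tau(M,\beta)$ is a lower bound for the Thurston norm of $\phi$.

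Fix a commutative field $\F$. If $\phi$ factors through a locally indicable amenable quotient $G$ of $\pi_1(M)$, then the quotient field of $\F[G]$ gives a one--dimensional $\phi$--compatible representation $\varphi_G$. Extending work of Cochran \cite{Co04} and Harvey \cite{Ha06}, Friedl \cite[Theorem~1.3]{Fr07} showed that
\begin{equation}\label{eq:mono}
\deg\tau(M,\varphi_G\otimes\alpha)\ \geq\ \deg\tau(M,\varphi_H\otimes\alpha)
\end{equation}
for all epimorphisms $G\to H\to\Z$ of such groups and all $\alpha:\pi_1(M)\to\GL(\F,d)$.

The representation $\varphi_G$ makes sense whenever $\F[G]$ has a \emph{Hughes--free} skew field (cf.\ Section~\ref{sec:fields}). For $\F=\Q$ this holds for all locally indicable groups \cite{JL20}, and the degree is then, up to sign, an $L^2$--Euler characteristic \cite{FL19}. Friedl and L\"uck \cite{FL19} obtained comparison results for groups that are residually locally indicable and elementary amenable. Jaikin-Zapirain \cite{Ja21} calls $G$ a \emph{Lewin group} if all its crossed products have Hughes--free skew fields and these are universal. He showed that locally indicable amenable groups, residually torsion--free nilpotent groups and free--by--cyclic groups are Lewin, and he conjectured that all locally indicable groups are \cite[Conjecture~1]{Ja21}. Recently S\'anchez-Peralta \cite{SP26} confirmed this for 3--manifold groups, and deduced that an epimorphism of knot groups cannot increase the genus.

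Our first theorem replaces amenability by a condition on the kernel of $G\to H$. Let $\cP_0$ be the class of groups that have a finite subnormal series with residually torsion--free nilpotent factors. Let $\cP$ be the subclass for which the factors can be taken residually (finitely generated torsion--free nilpotent). The class $\cP$ contains all poly--free and poly--surface groups (the surfaces being orientable). The class $\cP_0$ also contains all poly--torsion--free--abelian (PTFA) groups.

\begin{theorem}\label{thm:main}
Let $\alpha:\pi_1(M)\to\GL(\F,d)$ be a representation, and suppose that $\phi$ is a composite of epimorphisms $\pi_1(M)\to G\to H\to\Z$, where $H$ is Hughes--free embeddable. Assume that the kernel of $G\to H$ lies in $\cP$, or that it lies in $\cP_0$ and $\F$ has characteristic zero. Then $G$ is Hughes--free embeddable and the following hold.
\begin{enumerate}
\item The inequality \eqref{eq:mono} holds.
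\item If $H$ is a Lewin group, then
\[ \deg\tau(M,\varphi_G\otimes\alpha)\ \geq\ \tfrac1e\deg\tau(M,\beta\otimes\alpha) \]
for every $\phi$--compatible representation $\beta:G\to\GL(\kt,e)$ such that $\F$ is central in $\kt$.
\end{enumerate}
\end{theorem}

Part (2), with $G=H$ amenable, contains Friedl's theorem and answers the first question in \cite[Section~8]{Fr07} affirmatively. For $G=H$ the proof assembles ideas of Jaikin-Zapirain \cite{Ja21} and of Kielak and Sun \cite{KS24}. The new step is the passage through the kernel, which also enlarges the known class of Lewin groups.

\begin{theorem}\label{thm:lewin}
If $G$ has a normal subgroup $L\in\cP$ such that $G/L$ is a Lewin group, then $G$ is a Lewin group. In particular all poly--free groups are Lewin groups.
\end{theorem}

One would like to have \eqref{eq:mono} for all locally indicable groups, and Jaikin-Zapirain's conjecture would imply this. It is false. We write $X(K)$ for the exterior of a knot $K\subset S^3$ and $\Delta_K$ for its Alexander polynomial. Recall that for $H=\Z$ we have $\deg\tau(X(K),\varphi_H)=\deg\Delta_K-1$ over $\Q$.

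\begin{theorem}\label{thm:knots}
There is a finitely generated, locally indicable, Hughes--free embeddable group $G$ with $H_1(G)=\Z$ and with the following properties.
\begin{enumerate}
\item There are a knot $K$ and an epimorphism $\pi_1(X(K))\to G$ such that $\tau(X(K),\varphi_G)$ is not defined, for any field $\F$.
\item For every $k\geq1$ there are a knot $K$ and an epimorphism $\pi_1(X(K))\to G$ such that, for every field $\F$,
\[ -\infty<\deg\tau(X(K),\varphi_G)\leq\deg\Delta_K-1-k. \]
\end{enumerate}
Moreover $G$ has a locally PTFA normal subgroup whose quotient lies in $\cP$.
\end{theorem}

So a PTFA kernel cannot be replaced by a locally PTFA kernel in Theorem~\ref{thm:main}. The knots are built from the following matrix.

\begin{theorem}\label{thm:matrix}
Let $\Phi$ be a finitely generated group that contains a non--abelian free group. There are a finitely generated group $\Gamma=L\rtimes\Phi$, with $L$ locally PTFA, and a $12\times12$--matrix $A$ over $\Z[\Gamma]$ such that
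\begin{enumerate}
\item the image of $A$ over $\Z[\Phi]$ is the identity matrix;
\item $A$ is singular over every skew field whose multiplicative group contains $\Gamma$.
\end{enumerate}
If $\Phi$ is free, then $\Gamma$ is locally indicable and Hughes--free embeddable, but $\F[\Gamma]$ has no universal skew field for any field $\F$. In particular $\Gamma$ is not a Lewin group.
\end{theorem}

This disproves the universality part of Jaikin-Zapirain's conjecture. We say nothing about its other part, the existence of Hughes--free skew fields in general.

In Section~\ref{sec:fields} we collect what we need about skew fields. Section~\ref{sec:ext} compares ranks in group extensions and proves Theorem~\ref{thm:lewin}. In Section~\ref{sec:degrees} we pass from ranks to degrees, prove Theorem~\ref{thm:main}, and show that universality is also necessary for monotonicity. Theorems~\ref{thm:matrix} and~\ref{thm:knots} are proved in Sections~\ref{sec:matrix} and~\ref{sec:knots}, and Section~\ref{sec:questions} lists some open questions.

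\section{Skew fields and ranks}\label{sec:fields}

\subsection{Hughes--free skew fields}
Let $G$ be a locally indicable group and let $E*G$ be a crossed product over a skew field $E$. Suppose that $E*G$ is a subring of a skew field $\D$ and generates it. For a subgroup $U\subset G$ let $\D_U$ be the skew subfield generated by $E*U$.

\begin{definition}
We call $\D$ \emph{Hughes--free} if the following holds. Whenever $U\subset G$ is finitely generated, $N$ is the kernel of an epimorphism $U\to\Z$, and $u\in U$ maps to a generator, the powers $u^i$ are left linearly independent over $\D_N$. The group $G$ is \emph{Hughes--free embeddable} if every crossed product $E*G$ has a Hughes--free skew field.
\end{definition}

We write $\rk_{E*G}(A)$ for the rank of a matrix $A$ over the Hughes--free skew field of $E*G$. We use the following published results.

\begin{theorem}\label{thm:facts}
\begin{enumerate}
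\item \textup{\cite{Hu70}} A Hughes--free skew field is unique up to isomorphism over $E*G$.
\item \textup{\cite[Corollary~8.3]{Gr20}} If $\D$ is Hughes--free and $U\subset G$ is any subgroup, then elements of $G$ in distinct cosets $Ug$ are left linearly independent over $\D_U$.
\item \textup{\cite{Hu72,Sa08,Ja21}} Bi--orderable groups and locally indicable amenable groups are Hughes--free embeddable. So is any extension of one Hughes--free embeddable group by another.
\item \textup{\cite[Theorem~1.2]{Ja21}} Let $G_1\supset G_2\supset\cdots$ be normal subgroups of $G$ with trivial intersection. Suppose that every $G/G_k$ is locally indicable and that every $E[G/G_k]$ has a Hughes--free skew field. Then so does $E[G]$, and
\[ \rk_{E[G]}(A)=\lim_{k\to\infty}\rk_{E[G/G_k]}(A_k), \]
where $A_k$ denotes the image of $A$.
\end{enumerate}
\end{theorem}

The next lemma is used repeatedly.

\begin{lemma}\label{lem:restrict}
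Let $G_0\subset G$, and let $f:E_0*G_0\to E*G$ be a ring homomorphism of crossed products with $f(E_0g)\subset Eg$ for all $g\in G_0$. If $E*G$ has a Hughes--free skew field, then so does $E_0*G_0$, and $\rk_{E_0*G_0}(A)=\rk_{E*G}(f(A))$.
\end{lemma}

\begin{proof}
The map $f$ is injective. The skew subfield generated by its image inherits the linear independence condition, so Theorem~\ref{thm:facts}(1) applies.
\end{proof}

A homomorphism from a ring $R$ to a skew field $\D$ generated by its image is \emph{universal} if every matrix over $R$ has rank over $\D$ at least as large as its rank under any other homomorphism from $R$ to a skew field. A Hughes--free embeddable group is a \emph{Lewin group} if the Hughes--free skew fields of all its crossed products are universal.

Now let $G$ be Hughes--free embeddable, let $\phi:G\to\Z$ be an epimorphism with kernel $G'$, and choose $\mu\in G$ with $\phi(\mu)=1$. Let $\K(G')$ be the Hughes--free skew field of $\F[G']$, and let $\gamma$ be the automorphism induced by conjugation with $\mu$. We define
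\[ \varphi_G:G\to\GL(\K(G')_\gamma[t^{\pm1}],1),\qquad g\mapsto g\mu^{-\phi(g)}t^{\phi(g)}. \]
For amenable $G$ this is the representation of \cite[Section~5.2]{Fr07}.

\subsection{Twisting}
Let $\K$ be a skew field that contains $\F$ in its center, and let $\rho:G\to\GL(\K,e)$ be a representation. For a matrix $A$ over $\F[G]$, let $A^\rho$ be the matrix over $\K[G]$ obtained by substituting $\rho(g)g$ for each $g$. For complex representations the following lemma is due to Kielak and Sun \cite{KS24}. We give a short proof in the setting that we need.

\begin{lemma}\label{lem:twist}
If $G$ is Hughes--free embeddable, then
$\rk_{\K[G]}(A^\rho)=e\cdot\rk_{\F[G]}(A)$.
\end{lemma}

\begin{proof}
Let $Y=(y_{ij})$ be an $e\times e$--matrix of indeterminates. The free $\K$--ring $\K_\F\langle y_{ij}\rangle$, in which the $y_{ij}$ commute with $\F$, is a free ideal ring, and so it embeds in a universal skew field $E$ \cite[Section~5.4]{Coh95}. Since $Y$ can be specialized to the identity, it is invertible over $E$. Let $g\in G$ act trivially on $\K$ and by $Y\mapsto\rho(g)^{-1}Y$. This action extends to $E$, because the universal skew field is unique.

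Over the crossed product $E\rtimes G$ we have $\rho(g)g\,Y=Yg$. Hence $A^\rho$ is equivalent over $E\rtimes G$ to the block sum of $e$ copies of $A$. Now apply Lemma~\ref{lem:restrict} to the inclusions of $\K[G]$ and $\F[G]$ in $E\rtimes G$.
\end{proof}

\section{Ranks and group extensions}\label{sec:ext}

In this section $\K$ is a skew field, $H$ is a Hughes--free embeddable group, and $G\to H$ is an epimorphism with kernel $L$. We write $\bar A$ for the image over $\K[H]$ of a matrix $A$ over $\K[G]$.

\begin{proposition}\label{prop:rank}
Suppose that $L\in\cP$, or that $L\in\cP_0$ and $\K$ has characteristic zero. Then $G$ is Hughes--free embeddable, and
\begin{equation}\label{eq:rank}
\rk_{\K[G]}(A)\geq\rk_{\K[H]}(\bar A)
\end{equation}
for every matrix $A$ over $\K[G]$.
\end{proposition}

\subsection{Abelian kernels}
The idea is to deform the trivial character of $L$ along a generic formal arc, a construction on which $H$ acts.

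\begin{lemma}\label{lem:abelian}
Suppose that $L$ is torsion--free abelian. If $\K$ has positive characteristic, suppose also that homomorphisms $L\to\Z$ separate points. Then \eqref{eq:rank} holds.
\end{lemma}

\begin{proof}
By the Kaloujnine--Krasner theorem, $G$ embeds in $V\rtimes H$, compatibly with the maps to $H$, where $V$ is the group of all functions $H\to L$. The group $V$ satisfies the hypotheses imposed on $L$, and $V\rtimes H$ is Hughes--free embeddable by Theorem~\ref{thm:facts}(3). By Lemma~\ref{lem:restrict} we may assume that $G=V\rtimes H$.

Let $k_0$ be the prime field of $\K$. Let $R$ be the commutative $k_0$--algebra with generators $r_j(v)$, for $v\in V$ and $j\geq1$, and with the relations which say that
\[ \eta(v)=1+\sum_{j\geq1}r_j(v)\eps^j \]
defines a homomorphism $V\to R[[\eps]]^\times$. This construction is functorial in $V$ and commutes with direct limits. For $V=\Z^n$ it gives a polynomial ring. Hence $\K\otimes_{k_0}R$ is a direct limit of domains, and so it is a domain. It is also the union of the Noetherian subrings $\K\otimes_{k_0}R_0$, with $R_0\subset R$ finitely generated, so it is an Ore domain. Let $E$ be its quotient field. The group $H$ acts on $E$ and fixes $\K$.

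We claim that the $H$--equivariant ring homomorphism $\eta:\K[V]\to E[[\eps]]$ is injective. Given distinct elements $v_1,\dots,v_m\in V$, choose a homomorphism $\xi$ that takes distinct values on them, with values in $\Q$ in characteristic zero and in $\Z$ otherwise. The homomorphism $v\mapsto(1+\eps)^{\xi(v)}$ is obtained from $\eta$ by a specialization $R\to k_0$. The series $(1+\eps)^{\xi(v_i)}$ are distinct integral powers of a single series $z$ with $z-1$ of order one, so they are linearly independent over $\K$. This proves the claim.

Therefore $\eta$ extends to the quotient field $\K(V)$ of $\K[V]$. Let $\E$ be the Hughes--free skew field of $E\rtimes H$. With $\eps$ central we obtain an embedding
\[ \K(V)\rtimes H\longrightarrow\E((\eps)). \]
For $N\subset H$, the skew subfield generated by $\K(V)\rtimes N$ lies in $\E_N((\eps))$. Elements of $H$ that are independent over $\E_N$ remain independent over $\E_N((\eps))$, as one sees by comparing coefficients of $\eps$. So the image generates a Hughes--free skew field of $\K(V)\rtimes H$. By Theorem~\ref{thm:facts}(2), applied to the subgroups $V\rtimes N$, the Hughes--free skew field of $\K[G]$ is also Hughes--free for $\K(V)\rtimes H$. By uniqueness the two agree.

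Thus $\rk_{\K[G]}(A)$ is the rank over $\E((\eps))$ of a matrix with entries in $\E[[\eps]]$ and constant term $\bar A$. A square matrix over $\E[[\eps]]$ with invertible constant term is invertible. Hence this rank is at least the rank of $\bar A$ over $\E$, which is $\rk_{\K[H]}(\bar A)$ by Lemma~\ref{lem:restrict}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rank}}
Let $\cN$ be the class of torsion--free nilpotent groups, which we require to be finitely generated if $\K$ has positive characteristic. For a group $L$ let $L_k$ be the intersection of the kernels of all homomorphisms from $L$ to groups in $\cN$ of class less than $k$. These subgroups are characteristic and $L_1=L$. If $N\in\cN$ has class at most $k$, then $N/Z(N)$ lies in $\cN$ and has class less than $k$. So every homomorphism $L\to N$ sends $L_k$ into the center $Z(N)$. It follows that $L_k/L_{k+1}$ embeds in a product of abelian groups in $\cN$, and hence satisfies the hypotheses of Lemma~\ref{lem:abelian}.

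Assume first that $L$ is residually in $\cN$, that is, $\bigcap_kL_k=1$. Then $L$ is bi--orderable, so $G$ is Hughes--free embeddable. The same holds for all $G/L_k$. By Lemma~\ref{lem:abelian} the ranks of $A$ over the rings $\K[G/L_k]$ form a non--decreasing sequence that starts with $\rk_{\K[H]}(\bar A)$. By Theorem~\ref{thm:facts}(4) its limit is $\rk_{\K[G]}(A)$.

In general there is a subnormal series $L=N_0\supset\dots\supset N_m=1$ whose factors are residually in $\cN$. Put $L^{[0]}=L$ and $L^{[j+1]}=\bigcap_k(L^{[j]})_k$. These subgroups are normal in $G$, and $L^{[j]}/L^{[j+1]}$ is residually in $\cN$. By induction $L^{[j]}\subset N_j$, so $L^{[m]}=1$. We now apply the previous case to $G/L^{[j+1]}\to G/L^{[j]}$ for $j=0,\dots,m-1$. \qed

\subsection{Proof of Theorem~\ref{thm:lewin}}
Put $H=G/L$. The group $G$ is Hughes--free embeddable by Proposition~\ref{prop:rank}. Let $\rho:E*G\to\K$ be a homomorphism to a skew field. As in \cite{Ja21}, define $f:E*G\to\K[G]$ by $f(z)=\rho(z)g$ for $z\in Eg$. Lemma~\ref{lem:restrict}, Proposition~\ref{prop:rank} and universality for $\K[H]$ give
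\[ \rk_{E*G}(A)=\rk_{\K[G]}(f(A))\geq\rk_{\K[H]}(\overline{f(A)})\geq\rk\rho(A). \]
The last step uses the augmentation $\K[H]\to\K$. Finally, free groups are residually finitely generated torsion--free nilpotent, so poly--free groups lie in $\cP$. \qed

\section{From ranks to degrees}\label{sec:degrees}

\subsection{Computing the degree}
We first reduce the torsion to a single determinant.

\begin{lemma}[Friedl]\label{lem:B}
There are a square matrix $B$ over $\Z[\pi_1(M)]$ and an integer $c$ such that every $e$--dimensional $\phi$--compatible representation $\beta$ satisfies
\[ \deg\tau(M,\beta)=\deg\det\beta(B)-ce. \]
\end{lemma}

This is \cite[Lemmas~6.2, 6.6 and 6.7]{Fr07}. The matrix $B$ is a second boundary matrix with one row, and for closed manifolds also one column, deleted. Those lemmas are stated for the representations $\varphi_G\otimes\alpha$. Their proofs use only that $\det(1-\beta(g))$ has degree $e|\phi(g)|$ when $\phi(g)\neq0$, which holds for all $\phi$--compatible $\beta$ by \cite[Lemma~4.2]{Fr07}.

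The next lemma expresses degrees through ranks over $\K$. Related arguments appear in \cite{FK18,KS24}. Let $G$, $G'$ and $\mu$ be as in Section~\ref{sec:fields}, and let
\[ P=\sum_{i=0}^m\mu^iP_i, \]
where the $P_i$ are $n\times n$--matrices over $\F[G']$. Put $P_i=0$ for all other $i$. For $k\geq1$ let $P^+_k$ and $P^-_k$ be the block matrices $(\mu^{-b}P_{a-b}\mu^b)_{a,b}$, where
\[ 0\leq a,b<k\ \text{ for }P_k^+,\qquad -k<a-m,\,b\leq0\ \text{ for }P_k^-. \]
They are square matrices over $\F[G']$, with $P_1^+=P_0$ and $P_1^-=P_m$. We write $\nul$ for the size minus the rank of a square matrix over a skew field.

\begin{lemma}\label{lem:degree}
Let $\beta:G\to\GL(\kt,e)$ be $\phi$--compatible, with $\F$ central in $\kt$. Then
\[ \deg\det\beta(P)=mne-\sup_k\nul\beta(P_k^+)-\sup_k\nul\beta(P_k^-). \]
Each supremum is finite if and only if $\det\beta(P)\neq0$.
\end{lemma}

\begin{proof}
The matrix $\beta(P)$ has entries in $\Lambda=\K_\gamma[[t]]$. As right $\K$--vector spaces we have
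\[ (\Lambda/t^k\Lambda)^{ne}=\bigoplus_{0\leq b<k}\beta(\mu)^b\K^{ne}. \]
Since $P\mu^b=\sum_a\mu^a(\mu^{-b}P_{a-b}\mu^b)$, the matrix $\beta(P)$ acts on this space as $\beta(P_k^+)$. Row and column operations over $\Lambda$ turn $\beta(P)$ into a diagonal matrix with entries $t^{n_i}$, where $0\leq n_i\leq\infty$ and $t^\infty=0$. Then $\nul\beta(P_k^+)=\sum_i\min(n_i,k)$. The supremum over $k$ is $\sum_in_i$, which is the order of $\det\beta(P)$ at $t=0$.

The same argument, applied to $\beta(\mu^{-m}P)$ over $\K_\gamma[[t^{-1}]]$, shows that the second supremum is $mne$ minus the highest exponent in the expansion of $\det\beta(P)$ at $t=\infty$. The degree is this highest exponent minus the order at $t=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The group $G$ is Hughes--free embeddable by Proposition~\ref{prop:rank}. In the matrix $B$ of Lemma~\ref{lem:B}, replace each $g\in\pi_1(M)$ by $\alpha(g)$ times the image of $g$ in $G$. Multiplying by a power of $\mu$, we get a matrix $P$ over $\F[G]$ of the form considered above. For every $\beta$ as in Lemma~\ref{lem:degree} we have
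\[ \tfrac1e\deg\tau(M,\beta\otimes\alpha)=\tfrac1e\deg\det\beta(P)-cd. \]
The matrices $P_k^\pm$ do not depend on $\beta$. By Lemma~\ref{lem:degree} it therefore suffices to show that
\begin{equation}\label{eq:suff}
e\cdot\rk_{\F[G]}(A)\geq\rk\beta(A)\quad\text{for all matrices $A$ over $\F[G']$.}
\end{equation}
For $\beta=\varphi_H$ this is Proposition~\ref{prop:rank}, which proves (1). For (2) put $\K'=\K_\gamma(t)$ and regard $\beta$ as a representation over $\K'$. Lemma~\ref{lem:twist}, Proposition~\ref{prop:rank} and universality for $\K'[H]$ give
\[ e\cdot\rk_{\F[G]}(A)=\rk_{\K'[G]}(A^\beta)\geq\rk_{\K'[H]}(\overline{A^\beta})\geq\rk\beta(A). \]
This is \eqref{eq:suff}. \qed

\subsection{A converse}
Universality is not merely a convenient hypothesis.

\begin{proposition}\label{prop:converse}
Let $\F$ be a prime field, let $\Gamma$ be finitely generated and Hughes--free embeddable, and let $G=\Gamma\times\Z$, with $\phi$ the projection to $\Z$. The following are equivalent.
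\begin{enumerate}
\item The Hughes--free skew field of $\F[\Gamma]$ is universal.
\item We have $\deg\tau(M,\varphi_G)\geq\deg\tau(M,\beta)$ for every $M$, every epimorphism $\pi_1(M)\to G$, and every one--dimensional $\phi$--compatible representation $\beta$ of $G$ in the characteristic of $\F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Condition (1) gives \eqref{eq:suff} for $e=1$, and hence (2). Suppose that (1) fails. Passing to a submatrix and clearing denominators, we find a homomorphism $\rho:\F[\Gamma]\to\K$ to a skew field and an $n\times n$--matrix $A$ over $\Z[\Gamma]$ such that $\rho(A)$ is invertible and $\rk_{\F[\Gamma]}(A)<n$.

Let $M_0$ be the product of $S^1$ with a finite connected graph whose fundamental group maps onto $\Gamma$. The infinite cyclic cover of $M_0$ has finite type, so $M_0$ is acyclic over $\K_\gamma(t)$ for every $\phi$--compatible representation. Form $M$ by adding $n$ circles that map trivially to $G$, and $n$ two--cells such that the boundary matrix of $(M,M_0)$ is $A$. For the attaching maps one takes products of conjugates of the new circles and their inverses, one factor for each term of $A$. Then the torsion of $M$ is defined for $\beta(g,j)=\rho(g)t^j$, but not for $\varphi_G$.
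\end{proof}

\section{A singular matrix with invertible augmentation}\label{sec:matrix}

We now prove Theorem~\ref{thm:matrix}. The construction combines two familiar ingredients. One is the relation $bab^{-1}=a^2$, which appears around a cycle in Higman's group. We impose it along the non--backtracking paths of a tree, where there are no cycles. The other is the eigenvalue $1$ of the non--backtracking operator of the tree, which comes from the non--vanishing of the first $L^2$--Betti number of a free group.

\subsection{The group}
Let $\mathcal S_m$ be the class of groups that have a normal series of length $m$ with torsion--free abelian factors, possibly trivial. It is closed under subgroups, direct products and reduced products.

\begin{lemma}\label{lem:W}
There is a group $W$ with elements $b_0,b_1,\dots$ such that $b_0\neq1$, such that $b_{j+1}b_jb_{j+1}^{-1}=b_j^2$ for all $j$, and such that any $m$ of the $b_j$ generate a group in $\mathcal S_m$.
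\end{lemma}

\begin{proof}
Let $W_0=\langle c_0\rangle$ be infinite cyclic. Given $W_n$ and an element $c_n\in W_n$ of infinite order, let $c_n$ act on $\Q$ as multiplication by $2$, and put
\[ V_{n+1}=\Z[W_n]\otimes_{\Z[\langle c_n\rangle]}\Q,\qquad W_{n+1}=V_{n+1}\rtimes W_n,\qquad c_{n+1}=1\otimes1. \]
Then $c_{n+1}$ has infinite order and $c_nc_{n+1}c_n^{-1}=c_{n+1}^2$. The retraction $W_{n+1}\to W_n$ kills $c_{n+1}$ and has torsion--free abelian kernel. By induction on $m$, any $m$ of the $c_n$ therefore generate a group in $\mathcal S_m$. Now let $W=\prod_nW_n/\bigoplus_nW_n$, and let $b_j$ be the class of the sequence $(c_{n-j})_{n\geq j}$.
\end{proof}

Choose two commutators $x,y\in\Phi$ that freely generate a free group $F$, and put $S=\{x,x^{-1},y,y^{-1}\}$. Let $W^\Phi$ be the group of all functions $\Phi\to W$. We form $W^\Phi\rtimes\Phi$, where $(gfg^{-1})(v)=f(g^{-1}v)$. For $s\in S$ define $a_s\in W^\Phi$ by
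\[ a_s(v)=\begin{cases} b_{|v|}&\text{if $v\in F$ and the reduced word $v$ does not begin with $s$,}\\ 1&\text{otherwise.}\end{cases} \]
Here $|v|$ is the word length in $F$. Since $a_s(1)=b_0$, we have $a_s\neq1$.

Let $L$ be the group generated by the $\Phi$--conjugates of the four elements $a_s$. Put $\Gamma=L\rtimes\Phi$, which is finitely generated, and $\Gamma_0=\langle x,y,a_s\ (s\in S)\rangle\subset\Gamma$. The generators of $L$ take values in $\{1,b_0,b_1,\dots\}$. So any $m$ of them generate a subgroup of a direct product of groups in $\mathcal S_m$. Hence $L$ is locally PTFA, and in particular locally indicable and amenable.

\begin{lemma}\label{lem:rel}
Let $s,r\in S$ with $r\neq s^{-1}$, and put $b=sa_rs^{-1}$. Then $ba_sb^{-1}=a_s^2$.
\end{lemma}

\begin{proof}
We check this at each $v\in\Phi$. There is nothing to prove if $a_s(v)=1$. Otherwise $v\in F$ does not begin with $s$. Then $s^{-1}v$ is a reduced word of length $|v|+1$ that begins with $s^{-1}\neq r$. So $b(v)=a_r(s^{-1}v)=b_{|v|+1}$, while $a_s(v)=b_{|v|}$.
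\end{proof}

\subsection{The matrix}
We index rows and columns by the twelve pairs $(s,r)\in S^2$ with $r\neq s^{-1}$. Define the matrix $A$ over $\Z[\Gamma_0]$ through its action on column vectors:
\begin{equation}\label{eq:A}
(Aw)_{s,r}=(1+a_s-sa_rs^{-1})\,w_{s,r}-(1-a_s^2)\,s\sum_{u\neq r^{-1}}w_{r,u}.
\end{equation}
If all $a_s$ are replaced by $1$, then $A$ becomes the identity matrix.

\begin{proposition}\label{prop:singular}
The matrix $A$ is singular over every skew field whose multiplicative group contains $\Gamma_0$.
\end{proposition}

\begin{proof}
In such a skew field define the non--zero elements
\[ p_x=(1-x^{-1})^{-1},\quad p_y=-(1-y^{-1})^{-1},\quad p_{x^{-1}}=-x^{-1}p_x,\quad p_{y^{-1}}=-y^{-1}p_y. \]
Then $\sum_{u\in S}p_u=1-1=0$, and $p_r=-rp_{r^{-1}}$ for all $r\in S$. Therefore
\[ p_r=r\sum_{u\neq r^{-1}}p_u. \]
Put $w_{s,r}=(a_s-1)sp_r$, which is non--zero. The last equation gives
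\[ \sum_{u\neq r^{-1}}w_{r,u}=(a_r-1)p_r. \]
Fix $(s,r)$, and write $a=a_s$ and $b=sa_rs^{-1}$. By Lemma~\ref{lem:rel} we have $ba=a^2b$, which is equivalent to
\[ (1+a-b)(a-1)=(1-a^2)(b-1). \]
Multiply this on the right by $sp_r$. Since $(b-1)s=s(a_r-1)$, we obtain
\[ (1+a-b)\,w_{s,r}=(1-a^2)\,s\,(a_r-1)p_r=(1-a^2)\,s\sum_{u\neq r^{-1}}w_{r,u}. \]
Hence $Aw=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
We have shown (1) and (2). If $\Phi$ is free, then $\Gamma$ is locally indicable, and it is Hughes--free embeddable by Theorem~\ref{thm:facts}(3). In particular $\F[\Gamma]$ embeds in a skew field. So it would also embed in a universal skew field, and $A$ would be singular there by (2). But $A$ has rank $12$ under the augmentation $\F[\Gamma]\to\F$, which contradicts universality.
\end{proof}

\begin{remark}
For free $\Phi$, the theorem of Gersten \cite{Ge83} and Howie--Schneebeli \cite{HS83} shows that $A$ is injective on $\Z[\Gamma]^{12}$. The proof of \eqref{eq:mono} in \cite[Lemma~6.3]{Fr07} passes from the group ring to the skew field by flatness of Ore localizations. This is the step that fails here: the entries of $w$ have no common right denominator.
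\end{remark}

\section{Knots}\label{sec:knots}

\subsection{The coefficient group}
We take $\Phi$ free of rank two in Section~\ref{sec:matrix}, and we embed $\Gamma_0$ in a quotient of the group of a fibered knot.

\begin{lemma}\label{lem:G}
There are a fibered knot $J$ and a quotient $G$ of $\pi_1(X(J))$, with $H_1(G)=\Z$, such that
\begin{enumerate}
\item $G$ has a locally PTFA normal subgroup whose quotient lies in $\cP$;
\item the kernel $G'$ of $G\to\Z$ contains $\Gamma_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be the trefoil group, let $\mu\in Q$ be a meridian, and let $\Omega$ be the infinite set $Q/\langle\mu\rangle$. Form the restricted wreath product $\Gamma^{(\Omega)}\rtimes Q$. We identify $\Gamma$ with the summand at the trivial coset, so that $\Gamma$ commutes with $\mu$.

Each of the six generators $x,y,a_s$ of $\Gamma_0$ is a commutator in $\Gamma$. For $a_s$ this follows from Lemma~\ref{lem:rel}. Choose a finite set $Y\subset\Gamma$, with $1\in Y$, such that each of these generators has the form $[c,c']$ with $c,c'\in Y$. Let $J$ be a connected sum of trefoils indexed by $Y$. It is fibered, and its group is the free product of copies of $Q$ amalgamated along $\langle\mu\rangle$. Map the copy with index $c$ by $q\mapsto cqc^{-1}$. These maps agree on $\mu$, so they define a homomorphism on $\pi_1(X(J))$. Let $G$ be its image. It maps onto $Q$, so $H_1(G)=\Z$.

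The subgroup $G\cap L^{(\Omega)}$ is normal and locally PTFA, and the quotient embeds in $\Phi^{(\Omega)}\rtimes Q$. The group $\Phi^{(\Omega)}$ is residually free, $Q$ is free--by--cyclic, and $\cP$ is closed under subgroups and extensions. This proves (1).

Choose $q,q'\in Q$ such that $1,q,q'$ lie in distinct cosets of $\langle\mu\rangle$. For $c,c'\in Y$ the elements $c\cdot(qc^{-1}q^{-1})$ and $c'\cdot(q'c'^{-1}q'^{-1})$ lie in $G$. Their supports in $\Omega$ meet at most in the trivial coset, so their commutator is $[c,c']$. This proves (2).
\end{proof}

By (1), Proposition~\ref{prop:rank} and Theorem~\ref{thm:facts}(3), the group $G$ is locally indicable and Hughes--free embeddable. It is the normal closure of $\mu$.

\subsection{Realizing matrices by ribbon concordances}
Let $g$ be the genus of $J$. For a matrix $C$ over $\Z[G]$, let $C^*$ be its transpose with all group elements inverted.

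\begin{lemma}\label{lem:ribbon}
Let $D$ be an $n\times n$--matrix over $\Z[G]$, and put $C=I+(\mu-1)D$. There are a knot $K$ and an epimorphism $\pi_1(X(K))\to G$ such that every one--dimensional $\phi$--compatible representation $\beta$ of $G$ satisfies
\[ \deg\tau(X(K),\beta)=2g-1+\deg\det\beta(C)+\deg\det\beta(C^*). \]
\end{lemma}

\begin{proof}
Put $\pi=\pi_1(X(J))$, and denote the meridian of $J$ also by $\mu$. Add to $J$ a split unlink with meridians $m_1,\dots,m_n$, and put $z_j=m_j\mu^{-1}$. The group of the resulting link is $\pi*\langle z_1,\dots,z_n\rangle$. Extend $\pi\to G$ to this group by $z_j\mapsto1$.

Let $w_i$ be a product of conjugates $hz_j^{\pm1}h^{-1}$ with $h\in\pi$, one for each term of each entry $D_{ij}$, chosen so that the Fox derivative $\partial w_i/\partial z_j$ maps to $D_{ij}$. Join the $i$--th unknot to $J$ by an orientation--compatible band whose core represents $w_i$, and let $K$ be the resulting knot. We obtain a ribbon concordance between $J$ and $K$. Its exterior $Z$ is built from $X(J)\times[0,1]$ by attaching $n$ one--handles, and then $n$ two--handles along the words
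\[ m_iw_i\mu^{-1}w_i^{-1}=z_i\mu w_i\mu^{-1}w_i^{-1} \]
(cf.\ \cite{Go81}). These words map trivially to $G$, so we get an epimorphism $\pi_1(Z)\to G$. Their Fox derivatives with respect to the $z_j$ map to $\delta_{ij}+(\mu-1)D_{ij}=C_{ij}$.

Dually, $Z$ is built from $X(K)\times[0,1]$ by attaching $n$ two--handles and $n$ three--handles. Hence $\pi_1(X(K))\to\pi_1(Z)\to G$ is onto. The handle complex of $(Z,X(J))$ lies in degrees $1$ and $2$, and that of $(Z,X(K))$ lies in degrees $2$ and $3$. The two complexes are dual, so up to sign their boundary matrices are $C$ and $C^*$, in an order that depends on conventions.

Since $J$ is fibered, $H_*(X(J);\kt)$ is the homology of the fiber with twisted coefficients in $\K$. In particular $X(J)$ is acyclic over $\K_\gamma(t)$. If $\beta(C)$ and $\beta(C^*)$ are invertible over $\K_\gamma(t)$, then $Z$ and $X(K)$ are acyclic as well. Conversely, suppose that $X(K)$ is acyclic. Then over $\K_\gamma(t)$ we have
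\[ H_*(Z,X(J))\cong H_*(Z)\cong H_*(Z,X(K)). \]
So this homology is concentrated in degree $2$. Its Euler characteristic is zero, so it vanishes, and both matrices are invertible. Thus the two sides of the formula are $-\infty$ simultaneously.

In the remaining case put $\delta(\cdot)=\sum_i(-1)^{i+1}\dim_\K H_i(\,\cdot\,;\kt)$. This is additive in long exact sequences, and $\delta(X(K))=\deg\tau(X(K),\beta)$ by \cite[Corollary~3.6]{Fr07}. We have $\delta(X(J))=2g-1$ and
\[ \delta(X(K))=\delta(X(J))+\delta(Z,X(J))-\delta(Z,X(K)). \]
The homology of $(Z,X(J))$ is a cokernel in degree $1$, and that of $(Z,X(K))$ is a cokernel in degree $2$. The $\K$--dimensions of these cokernels are the degrees of the two determinants \cite[Lemmas~3.2 and~3.5]{Fr07}. The formula follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:knots}}
Let $G$ be as in Lemma~\ref{lem:G}, and regard the matrix $A$ of \eqref{eq:A} as a matrix over $\Z[G']$. Its augmentation is the identity. By Proposition~\ref{prop:singular} it is singular over $\K(G')$, for every field $\F$.

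(1) Since $\mu$ normally generates $G$, the augmentation ideal of $\Z[G]$ is the two--sided ideal generated by $\mu-1$. Hence $A=I+U(\mu-1)V$ for some rectangular matrices $U$ and $V$ over $\Z[G]$. For matrices $T_1,T_2$ over any ring, $I+T_1T_2$ is invertible if and only if $I+T_2T_1$ is. So $C=I+(\mu-1)VU$ is singular under $\varphi_G$. By Lemma~\ref{lem:ribbon}, the torsion $\tau(X(K),\varphi_G)$ of the corresponding knot is not defined.

(2) Let $A_k$ be the block sum of $k$ copies of $A$, and put $n=12k$. Let $K$ be the knot that Lemma~\ref{lem:ribbon} associates to
\[ C=I+(\mu-1)\mu A_k=I-\mu A_k+\mu^2A_k. \]
Under the abelian representation $h\mapsto t^{\phi(h)}$, the determinants of $C$ and $C^*$ are $(1-t^{\pm1}+t^{\pm2})^n$. Therefore
\[ \deg\Delta_K-1=2g-1+4n. \]
Now apply Lemma~\ref{lem:degree} with $\beta=\varphi_G$. The lowest coefficient of $C$ is $I$, so all the matrices $C_j^+$ are block unitriangular and $\det\varphi_G(C)\neq0$. The highest coefficient $A_k$ has nullity at least $k$. Hence $\deg\det\varphi_G(C)\leq2n-k$. The highest coefficient of $\mu^2C^*$ is $I$, so in the same way $\det\varphi_G(C^*)$ is non--zero and has degree at most $2n$. By Lemma~\ref{lem:ribbon},
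\[ -\infty<\deg\tau(X(K),\varphi_G)\leq2g-1+4n-k=\deg\Delta_K-1-k. \]
This completes the proof. \qed

\section{Open questions}\label{sec:questions}

Proposition~\ref{prop:converse} identifies monotonicity with universality, but we have no group--theoretic description of the groups for which they hold. The following cases are not decided by our results.
\begin{enumerate}
\item Is every bi--orderable group a Lewin group? Thompson's group $F$ is a test case.
\item Does Lemma~\ref{lem:abelian} hold in positive characteristic for every torsion--free abelian kernel?
\item Let $H$ be a finitely generated, non--amenable, Hughes--free embeddable group. Does \eqref{eq:rank} fail for some extension of $H$ with locally indicable amenable kernel? By Theorem~\ref{thm:matrix} it does when $H$ contains a non--abelian free group.
\end{enumerate}

\end{document}
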